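# Critical Points of the Spin-One and Spin-$S$ Heisenberg Chains with Dimerization

Claude

*Autonomous unpublished manuscript*

**Abstract**

We prove that the antiferromagnetic spin-1 chain with an alternation $\delta$ of the nearest-neighbor exchanges has a gapless point at some $0<\delta_c<1$. At that point, the gap of a long ring of $N$ sites lies between $2/N$ and a constant times $(\ln N)/N$, and the spin correlation across the ring is bounded above and below by powers of $N$. The correlations are Hölder continuous in $\delta$, so the transition is not of first order. The same results hold for every spin $S$, with $0\le\delta_c<1$. In particular, no uniform Heisenberg chain dimerizes spontaneously. The main tool is a correlation inequality derived from the Lee–Yang theorem.

PACS numbers: 75.10.Jm, 75.50.Ee

---

The non-linear sigma model predicts that uniform Heisenberg chains are gapped for integer spin and critical for half-odd-integer spin. It also predicts that bond alternation can make a chain of any spin critical [1]. Pati, Chitra, Sen, Krishnamurthy and Ramasesha [2] tested this numerically for spin 1, with an alternation $\delta$ and a next-nearest-neighbor exchange $J_2$. They found that the boundary of the Haldane phase begins at a gapless point $(J_2,\delta)=(0,\,0.25\pm0.01)$, and other calculations agree [3]. The other end of that boundary was later identified as a first-order transition [4]. A change of topological character therefore does not by itself imply a critical point.

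Rigorous results have so far not separated these two possibilities. The spin-1 gap at $\delta=0$ now has a computer-assisted proof [5], which has been extended to other models, including $\delta=0.9$ [6]. Tasaki's index theorems [7] force a transition between $\delta=0$ and $\delta=1$, but they allow it to be discontinuous, and their $Z_2$ index is not expected to distinguish the two ends for even $S$. For half-odd-integer $S$, theorems of the Lieb–Schultz–Mattis type [8] leave open the alternative of spontaneous dimerization. (Much more is known for the integrable case $S=1/2$ [9].) In this Letter, we exclude a first-order transition and prove that a critical point exists, for every $S$ at $J_2=0$.

We consider rings with an even number $N\ge4$ of spins $S$ and the Hamiltonian
$$H=\sum_{j=1}^N J_j\,{\bf S}_j\cdot{\bf S}_{j+1},\qquad J_j=1-(-1)^j\delta,\qquad 0\le\delta\le1. \tag{1}$$
For $\delta<1$, the ground state is a unique singlet with a non-zero amplitude on every $S^z$-configuration having $S^z_{\rm tot}=0$ [10]. For $\delta=1$, it is a product of singlets with a triplet gap equal to 2. We set
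$$\sigma_j=(-1)^jS^z_j,\qquad M=\sum_j\sigma_j,\qquad \Gamma_{ij}=\langle\sigma_i\sigma_j\rangle .$$
We write $\Delta_N$ for the gap and $e(\delta)$ for the ground state energy per site as $N\to\infty$. The positive constants $c,C,\alpha,\gamma,N_0$ depend only on $S$; the values of $c$ and $C$ may change from line to line.

Our results are as follows.

**(i)** For all $\delta$ and $N$, the lowest excited level contains a triplet, and $\Delta_N\ge 2/N$.

**(ii)** For all $N$ and all sites $i\ne j$, at a distance $r$ on the ring,
$$|\Gamma_{ij}(\delta)|\le Cr^{-\alpha},\qquad |\Gamma_{ij}(\delta)-\Gamma_{ij}(\delta')|\le C|\delta-\delta'|^{\gamma}. \tag{2}$$
Moreover, $e(\delta)$ is continuously differentiable and $e'(0)=0$. Thus there is no first-order transition and no spontaneous dimerization.

**(iii)** There is a closed set $\mathcal C\subset[0,1)$ such that $\inf_N\Delta_N>0$ for $\delta\notin\mathcal C$. For $\delta\in\mathcal C$, all even $N\ge N_0$ and all odd $i-j$,
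$$\frac2N\le\Delta_N\le\frac{C\ln N}{N},\qquad \Gamma_{ij}\ge\frac{c}{N^{8}}. \tag{3}$$

**(iv)** The set $\mathcal C$ is non-empty for every $S$. It contains $0$ if $S$ is a half-odd integer, and it lies in $(0,1)$ if $S=1$.

The computer-assisted theorem of Ref. [5] is needed only to exclude $\delta=0$ for $S=1$. We first collect some known tools and derive the correlation inequality. We then prove (i)–(iv) in order.

For a staggered field $h\ge0$, let $\psi_h$ be the ground state of $H-hM$. Denote its energy by $E(h)$, its gap by $g(h)$ and its expectation values by $\langle\cdot\rangle_h$, and put $K=H-hM-E(h)$. Rotating the odd spins by $\pi$ about the $y$ axis turns $\sigma_j$ into $S^z_j$. It also turns $-{\bf S}_j\cdot{\bf S}_{j+1}$ into $\sum_aT^a_jT^a_{j+1}$, where the matrices $T^a=S^x,iS^y,S^z$ are real. We call this the rotated frame.

Two of the tools concern spin-1/2 Hamiltonians on an arbitrary graph,
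$$H'=\sum_{ab}H_{ab},\qquad H_{ab}=-\sum_{\mu=x,y,z} w^\mu_{ab}s^\mu_as^\mu_b,\qquad w^z_{ab}\ge|w^x_{ab}|,|w^y_{ab}| .$$
Consider the symmetric Trotter approximation to ${\rm Tr}\,e^{-\beta H'}$, and insert a matrix ${\rm diag}(1,y_{ak})$ on each spin $a$ in each time slice $k$. The Lee–Yang theorem of Asano, Suzuki and Fisher says that the result is non-zero if all $|y_{ak}|<1$ [11]. Rayudu and Takahashi deduced that $H'-h\sum_as^z_a$ has a unique ground state and a gap of at least $h/8$ for $h>0$ [12].

Both results apply to (1) in the rotated frame. To see this, write each spin as a sum of $2S$ spins 1/2, and add an isotropic ferromagnetic exchange within each site. The added term commutes with the rest of the Hamiltonian, and when it is made large it selects spin $S$ on every site. In particular,
$$g(h)\ge h/8. \tag{4}$$

The third tool is Gaussian domination [13]. For any real numbers $b_j$,
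$$K+\sum_jJ_j\Big[b_j(S^x_j+S^x_{j+1})+\tfrac12b_j^2\Big]\ge0. \tag{5}$$
We recall the proof to show that it allows $\delta,h\ne0$. Let $E_{kl}$ be the lowest eigenvalue of $A_k\otimes1+1\otimes A_l-\sum_nB_{kn}\otimes B_{ln}$, for $k,l=1,2$. Here all matrices are real, the $A_k$ are symmetric, and $B_{1n},B_{2n}$ are both symmetric or both antisymmetric. Then $2E_{12}\ge E_{11}+E_{22}$ [13].

Cut the ring into equal halves through two bonds. In the rotated frame, with $b=\pm b_j$, the $x$ part of a cut bond in (5) is $J_j$ times
$$-(S^x+\tfrac b2)\otimes(S^x-\tfrac b2)+(\tfrac b2S^x+\tfrac{b^2}8)\otimes1+1\otimes(-\tfrac b2S^x+\tfrac{b^2}8).$$
The two reflected operators therefore again have the form (5), with $b_j=0$ on the cut bonds. Among all configurations with values in $\{0,\pm b_1,\dots,\pm b_N\}$, choose a minimizer of the lowest eigenvalue with the fewest non-zero entries. If it had a non-zero entry, cutting through that bond would give a minimizer with fewer. Hence $b\equiv0$ is a minimizer, which proves (5).

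We now derive the correlation inequality. Let $X_k,Y_k$ be linear combinations of the $\sigma_j$ with non-negative coefficients. For finitely many $\beta_k\ge0$ with sum $\beta>0$, define
$$F(s,t)=\frac{{\rm Tr}\prod_{k}\exp(-\beta_kH+sX_k+tY_k)}{{\rm Tr}\,e^{-\beta H}}, \tag{6}$$
and put $m(t)=\partial_s\ln F(0,t)$ and $\kappa=\partial_s\partial_tF(0,0)$. We claim that, for all $s,t\ge0$,
$$\left|\ln\frac{F(s,t)}{F(s,0)F(0,t)}\right|\le s\int_0^t\frac{m(t')}{t'}\,dt',\qquad 0\le m(t)\le\kappa t. \tag{7}$$
In particular, the left side is at most $st\kappa$. A zero-field two-point function thus bounds the mutual influence of two fields of any strength. This is in the spirit of Newman's inequalities for Lee–Yang systems [14].

Suppose first that $F$ is a real polynomial with $F(0,0)=1$ and $F(-s,-t)=F(s,t)$, and that it has no zeros with ${\rm Re}\,s,{\rm Re}\,t>0$. Then $F(-ix,-iy)$ is a real polynomial without zeros for ${\rm Im}\,x,{\rm Im}\,y>0$. By the Helton–Vinnikov theorem, in the form given by Borcea and Brändén [15], any such polynomial equals $\pm\det(P_0+xP_1+yP_2)$, with real symmetric $P_k$ and $P_1,P_2\ge0$. Put $\Lambda=(P_1^{1/2},P_2^{1/2})$, and let $G_{kl}$ be the four blocks of the real symmetric matrix $\Lambda^TP_0^{-1}\Lambda$. Taking a Schur complement gives
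$$F(s,t)=\det\begin{pmatrix}1+isG_{11}&itG_{12}\\ isG_{21}&1+itG_{22}\end{pmatrix}=F(0,t)\,\det[1+sL(t)],$$
where
$$L(t)=iG_{11}+t\,G_{12}RG_{21},\qquad R=(1+itG_{22})^{-1}.$$

The Hermitian part of $L$ is $t\,G_{12}R^\dagger RG_{21}\ge0$. Hence $\|(1+sL)^{-1}\|\le1$, and $F\ge1$ for $s,t\ge0$. Let $\|\cdot\|_p$ denote the Schatten norms. Since $m(t)={\rm tr}\,L(t)$ is real,
$$m(t)/t=\|RG_{21}\|_2^2\le\|G_{21}\|_2^2=\kappa .$$
Also $L'(t)=G_{12}R^2G_{21}$, so $\|L'(t)\|_1\le m(t)/t$. It follows that
$$\Big|\partial_t\ln\frac{F(s,t)}{F(0,t)}\Big|=s\,\big|{\rm tr}\,[(1+sL)^{-1}L']\big|\le s\,\frac{m(t)}t ,$$
and integration gives (7).

The inequality survives locally uniform limits, because $F\ge1$ and $m(t)/t\le\kappa$. It therefore suffices to obtain (6) from such polynomials by successive limits. In the spin-1/2 Trotter approximation, the fields enter through factors $\exp(2\zeta s^z)$, where $\zeta=as+bt$ with $a,b\ge0$. By a further limit we may assume $a,b>0$. Replace each factor by $(1+2\zeta s^z/n)^n$. For ${\rm Re}\,\zeta>0$, this is a non-zero multiple of ${\rm diag}(1,y)$ with $|y|<1$. The resulting real polynomial has no forbidden zeros by the Lee–Yang theorem, and it is even by spin-flip symmetry. This proves (7).

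To prove (i), we may assume $\delta<1$. Set $h=0$, and let $\Delta^{\rm t}$ be the lowest triplet excitation energy. Take $X=\sum_j\lambda_j\sigma_j$ with $\lambda_j\in\{0,1,\dots,2S\}$. The function $F(s,t)=\langle e^{sX}e^{-\tau K}e^{tX}\rangle_0$ is a $\beta\to\infty$ limit of (6). Since $X\psi_0$ has total spin 1, we have $\kappa\le\|X\|^2e^{-\tau\Delta^{\rm t}}$. Eq. (7) at $s=t=1$ then gives, as $\tau\to\infty$,
$$\sum_{n\ne0}|\langle n|e^X|\psi_0\rangle|^2e^{-\tau(E_n-E_0)}=F(1,1)-F(1,0)F(0,1)=O(e^{-\tau\Delta^{\rm t}}).$$
An excited state with excitation energy below $\Delta^{\rm t}$ must therefore be orthogonal to every $e^X\psi_0$.

By the invertibility of Vandermonde matrices, the $e^X$ span all operators diagonal in the $S^z_j$. The vectors $e^X\psi_0$ thus span the sector $S^z_{\rm tot}=0$, which meets every multiplet. Hence $\Delta_N=\Delta^{\rm t}$. Finally, (5) with $b_j=-2/N$ reads $K\ge(4/N)S^x_{\rm tot}-2/N$. Applying this to a triplet state with $S^x_{\rm tot}=1$ gives $\Delta_N\ge2/N$.

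For (ii), we first bound the staggered magnetization by the complex rotation method of McBryan and Spencer [16], with (5) controlling the time direction. Divide the ring into cells $(2k-1,2k)$. Let $d_k$ be the distance, in cells, from cell $k$ to the cell containing site $i$. For $0<a\le1$, $\ell\ge1$ and $0\le t\le\ell$, define
$$\theta_k(t)=a\max\Big\{0,\ln\frac{\ell}{1+d_k+t}\Big\},\qquad\Theta_t=\sum_k\theta_k(t)\,(S^x_{2k-1}+S^x_{2k}).$$

The vector $\phi=e^{\pm\Theta_t}\psi_h$ is annihilated by $e^{\pm\Theta_t}Ke^{\mp\Theta_t}$. The Hermitian part of this operator differs from $K$ in two ways. The terms $S^y_{2k}S^y_{2k+1}+S^z_{2k}S^z_{2k+1}$ are multiplied by $\cosh(\theta_k-\theta_{k+1})$, and the field in cell $k$ is multiplied by $\cosh\theta_k$. The normalized expectation value in $\phi$ therefore obeys
$$\langle K\rangle_\phi\le C\sum_k\big[\cosh(\theta_k-\theta_{k+1})-1+h(\cosh\theta_k-1)\big]\le C\Big(\frac{a^2}{1+t}+h\ell^2\Big).$$
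Next we use (5), with $b_j\neq0$ only on the bonds inside the cells. Since $J_j\ge1$ there,
$$\Big|\frac d{dt}\ln\|\phi\|\Big|=|\langle\dot\Theta_t\rangle_\phi|\le\langle K\rangle_\phi+\tfrac12\sum_k\dot\theta_k^2\le C\Big(\frac{a^2}{1+t}+h\ell^2\Big).$$
As $\Theta_\ell=0$, integration gives $\ln\|e^{\pm\Theta_0}\psi_h\|\le C[a^2\ln(1+\ell)+h\ell^3]$.

Now fix $a$ sufficiently small. Any operator $O$ with $e^{-\Theta_0}Oe^{\Theta_0}=\ell^{-a}O$ then satisfies
$$|\langle O\rangle_h|\le\ell^{-a}\|O\|\,\|e^{\Theta_0}\psi_h\|\,\|e^{-\Theta_0}\psi_h\|\le C\|O\|\,\ell^{-a/2}e^{Ch\ell^3}.$$
Set $\alpha=a/6$. The first bound in (2) follows by taking $h=0$, $O=(S^y_i+iS^z_i)(S^y_j-iS^z_j)$ and $\ell=1+d_k$, where cell $k$ contains $j$. Taking instead $O=S^y_i+iS^z_i$ and $\ell=h^{-1/3}$ gives
$$|\langle\sigma_i\rangle_h|\le Ch^\alpha\qquad(0<h\le1). \tag{8}$$

We now apply (7) to $F(s,t)={\rm Tr}[e^{sX}e^{-\beta(H-tM)}]/{\rm Tr}\,e^{-\beta H}$, with $X=\lambda\sigma_i+\lambda'\sigma_j$ and $\lambda,\lambda'\in\{0,\dots,2S\}$. At fixed $N$, the constant $\kappa$ stays bounded as $\beta\to\infty$, because $\psi_0$ is unique and $\langle X\rangle_0=0$. Dominated convergence and (8) give
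$$\big|\ln\langle e^X\rangle_h-\ln\langle e^X\rangle_0\big|\le\int_0^h\langle X\rangle_t\,\frac{dt}t\le Ch^\alpha .$$
Since $\sigma_i\sigma_j$ is a fixed linear combination of these $e^X$,
$$|\langle\sigma_i\sigma_j\rangle_h-\Gamma_{ij}|\le Ch^\alpha. \tag{9}$$

At $0<h\le1$, the gap (4) controls the dependence on $\delta$. Let $O=\sum_{k=1}^{N/2}\sigma_{i+2k}\sigma_{j+2k}$ and $D=\partial H/\partial\delta$. On the complement of $\psi_h$ we have $K^{-1}\le K/g^2$. First-order perturbation theory and the Schwarz inequality then yield
$$|\partial_\delta\langle O\rangle_h|\le\frac2{g^2}\,\langle OKO\rangle_h^{1/2}\langle DKD\rangle_h^{1/2}\le\frac{CN}{h^2}.$$
The last step holds because $2\langle OKO\rangle_h=\langle[O,[K,O]]\rangle_h$ is a sum of at most $CN$ bounded terms, and similarly for $D$. Translation invariance and (9) now give
$$|\Gamma_{ij}(\delta)-\Gamma_{ij}(\delta')|\le C\big(h^\alpha+|\delta-\delta'|/h^{2}\big).$$
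Choosing $h=|\delta-\delta'|^{1/(2+\alpha)}$ proves (2) with $\gamma=\alpha/(2+\alpha)$.

On a finite ring, the derivative of the energy per site is $\frac32(\Gamma_{23}-\Gamma_{12})$. These functions of $\delta$ are equicontinuous and vanish at $\delta=0$. The Arzelà–Ascoli theorem therefore completes the proof of (ii).

For (iii), we use the finite-size criterion of Ref. [5] (see also Ref. [6]) and prove a converse to it. We first recall the criterion. In the rotated frame, approximate $Z(N,\beta)={\rm Tr}\,e^{-\beta H}$ by a Trotter product of the bond factors $1+\epsilon J_j\sum_aT^a_jT^a_{j+1}$, alternating between odd and even bonds. Each factor is a sum of four terms, each of which has the same real matrix on both sites. Tracing out an odd site gives a real matrix $W$, indexed by the sequences of terms chosen on its left and right bonds. An even site gives $W^T$. Thus $Z(N,\beta)$ is a limit of ${\rm Tr}(WW^T)^{N/2}$, with $W$ independent of $N$. Inequalities involving $W$ will always be derived before taking this limit.

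Define
$$u(N,\beta)=\ln\frac{Z(N,\beta)^2}{Z(N,2\beta)},\qquad v(N,\beta)=\ln\frac{Z(N,\beta)^2}{Z(2N,\beta)} .$$
Both have the form $-\ln\sum_np_n^2\ge0$ for a probability distribution $p_1\ge p_2\ge\dots$, and
$$u(2N,\beta)+2v(N,\beta)=v(N,2\beta)+2u(N,\beta). \tag{10}$$
For $u$, the bound $p_1\ge\sum_np_n^2$ shows that $x=\sum_{n>1}p_n/p_1\le e^u-1$. Doubling $\beta$ squares the weights, so $u(N,2\beta)\le2x^2\le3u(N,\beta)^2$ if $u(N,\beta)\le1/3$. The same bound holds for $v$ when $N$ is doubled.

Suppose that, for some $N$ and $\beta$,
$$u(N,\beta)<\tfrac1{54},\qquad v(N,2\beta)<\tfrac1{54}. \tag{11}$$
If these two quantities are at most $\varepsilon\le1/54$, then (10) and the squaring bounds give, in turn,
$$u(2N,\beta)\le3\varepsilon,\quad u(2N,2\beta)\le27\varepsilon^2,\quad v(N,4\beta)\le3\varepsilon,\quad v(2N,4\beta)\le27\varepsilon^2 .$$
Hence $u(2^kN,2^k\beta)$ and $v(2^kN,2^{k+1}\beta)$ are at most $\varepsilon_k=2^{-2^k}/27$.

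Since $WW^T\ge0$, the quantity $Z(n,\beta)^{1/n}$ is non-increasing in even $n$. For $2^kN\le n\le2^{k+1}N$, this implies
$$u(n,2^k\beta)\le\frac{n}{2^{k+1}N}\big[2u(2^kN,2^k\beta)+v(2^kN,2^{k+1}\beta)\big]\le3\varepsilon_k .$$
Thus $\exp(-2^k\beta\Delta_n)\le e^{3\varepsilon_k}-1\le2^{-2^k}$, or
$$\Delta_n\ge(\ln2)/\beta\qquad\text{for all even }n\ge N. \tag{12}$$

We define $\mathcal C$ as the set of $\delta$ for which (11) fails for every $N$ and $\beta$. It is closed, and the chain is gapped outside it by (12).

For the converse, let $\delta\in\mathcal C$, $N\ge8$ and $\beta=2N^2\ln(2S+1)$. By (i), the total Boltzmann weight of the excited states, relative to the ground state, is at most $(2S+1)^{-N}$ at both $\beta/2$ and $\beta$. Thus $u(N,\beta/2)<1/54$, and so $v(N,\beta)\ge1/54$. We will show that this forces correlations across the ring.

Any two sites $i,j$ with $i-j$ odd are exchanged by a reflection through two bonds. Let $A$ be the product of the matrices $W,W^T$ over the half ring containing $i$. Let $B$ be the same product with a term $-h\sigma_i$ added to the Hamiltonian. The other half contributes $A^T$, or $B^T$ if $-h\sigma_j$ is added. Take
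$$F(s,t)=\frac{{\rm Tr}\,e^{-\beta(H-s\sigma_i-t\sigma_j)}}{Z(N,\beta)},\qquad I=\ln\frac{F(h,h)}{F(h,0)F(0,h)} .$$
For $\hat A=A/\|A\|_2$ and $\hat B=B/\|B\|_2$, we have ${\rm Tr}\,\hat A\hat B^T=e^{-I/2}$. Therefore
$$\sqrt I\ge\|\hat A-\hat B\|_2\ge\|\hat B\|_4-\|\hat A\|_4,\qquad\|\hat A\|_4=e^{-v(N,\beta)/4}<0.996. \tag{13}$$

A strong field nearly cuts the ring, which makes $\|\hat B\|_4$ close to 1. To prove this, let $P$ project onto $\sigma_i=\sigma_j=S$. Regard $H_P=PHP$ as an operator on the other spins, with partition function $Z_P$. The bonds touching $i$ or $j$ have total norm at most $w=4S(S+1)$. The part of $H$ connecting $P$ to $1-P$ is therefore at least $-(2w^2/h)P-(h/2)(1-P)$, and
$$H-h(\sigma_i+\sigma_j)\ge H_P-2hS-\frac{2w^2}h+\Big(\frac h2-2w\Big)(1-P).$$
Consequently,
$${\rm Tr}\,BB^T\le\eta\,e^{2\beta hS}Z_P,\qquad\eta=e^{2\beta w^2/h}\big[1+(2S+1)^2e^{-\beta(h/2-2w)}\big].$$

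On the other hand, ${\rm Tr}(BB^T)^2$ is the partition function of a ring of $2N$ sites with fields on four of them. Fixing $\sigma=S$ on those sites can only lower it, by the variational principle. This leaves two independent copies of each segment of $H_P$, so ${\rm Tr}(BB^T)^2\ge e^{4\beta hS}Z_P^2$. Hence $\|\hat B\|_4\ge\eta^{-1/2}\ge0.999$ if $h=C\beta$ with $C$ large. Eqs. (7) and (13) now give
$$(0.003)^2\le I\le h^2\kappa .$$

Let $A_\tau$ be $A$ with $\sigma_i$ inserted at imaginary time $\tau$. The ratio $\|A_\tau\|_2^2/\|A\|_2^2$ is the equal-time thermal correlation $\Gamma^\beta_{ij}$, for every $\tau$. By the Schwarz inequality,
$$\kappa=\int_0^\beta\!\!\int_0^\beta d\tau\,d\tau'\,\frac{{\rm Tr}\,A_\tau A_{\tau'}^T}{\|A\|_2^2}\le\beta^2\,\Gamma^\beta_{ij}.$$
Thus $\Gamma^\beta_{ij}\ge c\beta^{-4}$. Since $|\Gamma^\beta_{ij}-\Gamma_{ij}|\le2S^2(2S+1)^{-N}$, we obtain $\Gamma_{ij}\ge cN^{-8}$ for $N\ge N_0$.

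For a unique ground state, the exponential clustering theorem [17] gives $|\Gamma_{ij}|\le C\exp[-c\,r\min(\Delta_N,1)]$. Taking an odd distance $r\ge N/2-1$, we find $\Delta_N\le C(\ln N)/N$ for large $N$. This also shows that $1\notin\mathcal C$, and completes the proof of (iii).

For (iv), we use the twist operator [8],
$$U=\exp\Big(\frac{2\pi i}N\sum_{j=1}^NjS^z_j\Big),\qquad z(\delta,h)=\langle U\rangle_h .$$
Its use as an order parameter, and the view of a path in the $(\delta,h)$ plane as a spin pump, come from Refs. [7,18]. We have
$$U^\dagger KU+UKU^\dagger-2K=2\Big(\cos\frac{2\pi}N-1\Big)\sum_jJ_j(S^x_jS^x_{j+1}+S^y_jS^y_{j+1}).$$
Taking the expectation value in $\psi_h$ gives
$$g(h)\,(1-|z|^2)\le C_0/N,\qquad C_0=2\pi^2S(S+1). \tag{14}$$
If $S$ is a half-odd integer and $\delta=h=0$, translation by one site changes the sign of $z$. Then $z=0$, so $2/N\le\Delta_N\le C_0/N$ and $0\in\mathcal C$.

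Now let $S$ be an integer, and suppose that $\mathcal C$ is empty. Each condition (11) holds on an open set of $\delta$. By compactness and (12), there is a $\Delta>0$ such that $\Delta_N\ge\Delta$ for all $\delta\in[0,1]$ and all large $N$.

It follows that $z$ has no zeros for large $N$. For $h>8C_0/N$, this is a consequence of (4) and (14). For $h\le8C_0/N$, the variational principle and (8) give
$$\Delta\,\big(1-|\langle\psi_0|\psi_h\rangle|^2\big)\le\langle H\rangle_h-E(0)\le h\langle M\rangle_h\le CN^{-\alpha}.$$
In this range, $z(\delta,h)-z(\delta,0)$ therefore tends to zero uniformly, while $|z(\delta,0)|\to1$ by (14).

Fix such an $N>4S$. The function $z$ extends continuously to $h=\infty$, where $\psi_h$ becomes the Néel state. It is then continuous and non-zero on the closed rectangle $0\le\delta\le1$, $0\le h\le\infty$. Its phase must return to its initial value around the boundary.

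The phase is constant on three sides. At $h=0$, $z$ is real by spin-flip symmetry. At $\delta=0$, it is real because the reflection $j\to N-j$ preserves $H-hM$ and, for integer $S$, maps $U$ to $U^\dagger$. At $h=\infty$, the state does not depend on $\delta$.

On the fourth side, $\delta=1$, the state is a product of identical pairs. Each pair has $S^z_{2k-1}+S^z_{2k}=0$, by continuity from $h=0$. Hence
$$z(1,h)=\big\langle e^{2\pi iS^z_2/N}\big\rangle_h^{N/2}.$$
The expectation value on the right has a positive real part. Its phase goes from $0$ at $h=0$ to $2\pi S/N$ at $h=\infty$. The phase of $z$ therefore changes by $\pi S\ne0$, which is a contradiction. So $\mathcal C$ is non-empty.

For $S=1$ and $\delta=0$, Ref. [5] proves that $\Delta_N>(\ln20)/784$ for all even $N\ge2304$. By (3), $0\notin\mathcal C$, which completes the proof of (iv).

We add one observation on the frustrated chain, in which $J_2\sum_j{\bf S}_j\cdot{\bf S}_{j+2}$ is added to (1). For $S=1$ and $2J_2+\delta=1$, the product of singlets is an eigenstate with energy $-(1+\delta)$ per site. Ref. [2] reports that it is the ground state down to about $\delta=0.136$. The valence-bond-solid state has $\langle{\bf S}_j\cdot{\bf S}_{j+r}\rangle=4(-1/3)^r$ for $r\ge1$ [19], so its energy per site on this line is $-(10+2\delta)/9$. This is lower whenever $\delta<1/7$. For long chains, the exactly dimerized segment must therefore end at some $\delta\ge1/7\simeq0.143$, which excludes most of the range $0.136\pm0.01$ allowed in Ref. [2].

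In summary, the dimerized Heisenberg chain of any spin has a critical point and no first-order transition. At every critical point the triplet gap closes as $1/N$, up to at most a logarithm, and the correlation across the ring obeys power-law bounds. For spin 1, this proves the existence of the gapless point reported in Ref. [2]. We have not located that point or shown that it is unique, and the powers in (2) and (3) are far from the value 1 expected from field theory. Frustration $J_2>0$ violates the Lee–Yang condition, so the rest of the gapless line will need a different argument.
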